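\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Hy}{{\mathbb H}}
\newcommand{\e}{\varepsilon}
\newcommand{\D}{\partial}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\nx}{\|\xi\|}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}

\begin{document}

\title{Ergodic potential wells in dimensions three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct confining polynomial potentials on $\R^3$ and $\R^4$ for which Newton's equation is ergodic on an entire regular energy surface. On that surface, the flow has non-zero Lyapunov exponents almost everywhere and is Bernoulli. The potentials are obtained by softening the walls of the billiard in a right-angled hyperbolic polytope, in such a way that the orbits running along a wall are parabolic in the normal direction. We prove that these systems have a strictly invariant cone field, and that this property survives all small perturbations satisfying two linear conditions on each wall. Finally, we show that the conditions can be met by polynomials.
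\end{abstract}

\maketitle

\section{Introduction}

The ergodic hypothesis was formulated for Hamiltonians of the form
\begin{equation}\label{eq:H}
H(q,p)=\tfrac12|p|^2+V(q),
\end{equation}
but very few smooth potentials are known to satisfy it. Knauf \cite{kn} proved ergodicity for potentials with Coulomb singularities on the flat 2-torus, and Donnay and Liverani \cite{dl} found smooth ergodic potentials on the same torus. With more degrees of freedom, the closest result is due to B\'alint and T\'oth \cite{bt}. They proved hyperbolicity, though not ergodicity, for a class of soft billiards with spherical scatterers. The other results point in the opposite direction. Smoothing a dispersing billiard can create elliptic orbits near tangencies and corners, in the plane \cite{tr} and in every dimension \cite{rrt}, and smooth systems of repelling particles have KAM-stable motions at high energy \cite{rt}. To our knowledge, it has been an open problem whether a Hamiltonian \eqref{eq:H} with a smooth potential and more than two degrees of freedom can be ergodic on a compact regular energy surface.

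In this paper, we show that it can. We construct polynomials $V$ on $\R^3$ and $\R^4$, tending to $+\infty$ at infinity, such that the flow on the whole surface $\{H=0\}$ is hyperbolic and Bernoulli. The result concerns one energy level, and our construction does not extend to dimension five or higher.

Much more is known when the kinetic energy may be chosen freely. There are Bernoulli geodesic flows on every closed 3-manifold \cite{k2}, on products of manifolds of low dimension \cite{bg2}, and, by a recent preprint, on a positively curved 2-sphere \cite{pc}. However, the Jacobi metric of \eqref{eq:H} is conformally flat, which is a severe restriction from dimension three on. Our starting point is that a hyperbolic polytope is conformal to a Euclidean domain. We replace its facets by steep cubic walls. The right angles make the corners almost separable, and a correction to the potential removes the linear term from the force normal to each facet. This prevents the formation of islands around the grazing orbits.

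Several ingredients come from earlier work. Degenerate invariant sets were used to build smooth Bernoulli systems by Katok \cite{k1}. Gerber \cite{g} and Burns and Gerber \cite{bg1} obtained analytic examples by perturbing while keeping finitely many derivatives fixed on such sets. Inside a wall, we use the cone determined by the first integral and the twist of an integrable system, as Donnay \cite{d} did for focusing arcs and Bunimovich and Del Magno \cite{bd} did for circular guides. The passage from cones to hyperbolicity and ergodicity follows Wojtkowski \cite{w} and Katok and Burns \cite{k2}.

Our potentials are also of interest in semiclassical analysis. The quantum ergodicity theorem of Helffer, Martinez and Robert \cite{hmr} assumes an ergodic energy surface, and the operators $-\frac{h^2}{2}\Delta+V$ on $\R^3$ obtained here satisfy this assumption at energy $0$.

The paper is organized as follows. In Section \ref{se:wells}, we define the potentials, state the main result and study the linearized motion inside the walls. In Section \ref{se:hyp}, we construct the cone field and prove hyperbolicity. Section \ref{se:erg} deals with ergodicity and the Bernoulli property. In Section \ref{se:poly}, we pass to polynomials and complete the proof.

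\section{Polyhedral wells}\label{se:wells}

Throughout, $d\in\{3,4\}$ and $\e>0$ is sufficiently small. In this section and up to the end of the proof of Theorem \ref{th:cone}, the positive constants $c,C$ and those implicit in $O(\cdot)$ are independent of $\e$, of the perturbation $\Psi$ introduced below, and of the orbit. We write $s^\pm=\max(\pm s,0)$.

\subsection{Definitions}

Let $\R^{d,1}$ be Minkowski space, with product $\ip{\cdot}{\cdot}$ and time coordinate $x^0$, and let $|\cdot|$ be the Euclidean norm. Set $\Hy=\{\ip xx=-1,\ x^0>0\}$ and $o=(1,0,\dots,0)$. Let $u_1,\dots,u_N\in\R^d$ be the unit vertices of the icosahedron ($d=3$) or of the 600-cell ($d=4$), and let $c_0=\max_{i\ne j}u_i\cdot u_j$. Define
\[
n_i=\frac{(\sqrt{c_0},u_i)}{\sqrt{1-c_0}},\qquad s_i(x)=\ip x{n_i},\qquad P=\{x\in\Hy:s_i(x)\le0\text{ for all }i\}.
\]
Then $P$ is the compact right-angled dodecahedron or 120-cell. We have $\ip{n_i}{n_i}=1$, $s_i(o)<0$, and
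\begin{equation}\label{eq:gram}
\ip{n_i}{n_j}=0\quad\text{or}\quad\ip{n_i}{n_j}<-1\qquad\text{for }i\ne j.
\end{equation}
A set $I$ of indices is \emph{orthogonal} if the $n_i$, $i\in I$, are pairwise orthogonal. By \eqref{eq:gram}, the set $\{i:\ip X{n_i}=0\}$ is orthogonal whenever $X\neq0$ and $\ip XX\le0$. Let $B_r$ be the closed Euclidean $r$-neighborhood of $P$ in $\R^{d,1}$. Fix $\delta>0$ so small that at every point of $B_{3\delta}$ we have $x^0>0$, $\sum(s_i^+)^2\le1$, and the set $\{i:s_i\ge-3\delta\}$ is orthogonal.

Let $U$ be a smooth function on a subset of $\R^{d,1}$, with Lorentzian gradient $\nabla U$. Consider the motion on $\Hy$ with potential $-U$ and energy zero. It obeys
\begin{equation}\label{eq:motion}
\ddot x=F[U]:=\nabla U+\big(2U+dU(x)\big)x,\qquad\ip{\dot x}{\dot x}=2U,
\end{equation}
where $dU(x)$ is the derivative of $U$ at $x$ in the direction $x$.

\begin{definition}
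The function $U$ is \emph{admissible} if, for every $i$, the function $\ip{F[U]}{n_i}$ is $s_i^2$ times a smooth function.
\end{definition}

This is a linear condition. To construct a solution, fix smooth functions $f,w$ on $\R$ such that $f'>0$ on $(-\infty,0)$ and
\[
f(\eta)=\eta,\ \ w(\eta)=0\quad(\eta\le-\tfrac12),\qquad f(\eta)=-\eta^2,\ \ w(\eta)=\eta^3/3\quad(\eta\ge-\tfrac14).
\]
Put $a=f+w'$ and $\chi(\eta)=2\int_0^\eta(t-a(t))\,dt$. For $\eta\ge-\frac14$ we have $a=0$ and $\chi=\eta^2$, and $\chi$ is constant for $\eta\le-\frac12$. Define $k$ and $U_0$ on $B_{3\delta}$ by
\begin{equation}\label{eq:U0}
k^2+\e^2\sum_i\chi(\eta_i)=1,\qquad U_0=k^2\Big(\frac12-\e^2\sum_iw(\eta_i)\Big),\qquad\eta_i=\frac{ks_i}{\e}.
\end{equation}
For $\frac12\le k\le2$, the left side of the first equation equals $k^2(1+\sum(s_i^+)^2)$ up to an error $O(\e^2)$, and the same holds for the $k$-derivatives. So the equation has a unique solution in this range, which is a smooth function of $s_1,\dots,s_N$.

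We call an index $i$ \emph{active} at $x$ if $s_i(x)\ge-\e$. The derivatives of $k$ and $U_0$ with respect to inactive $s_j$ vanish. We write $F=F[U_0]$, $F_i=\ip F{n_i}$, and
\[
\mu=\frac{1-\e^2\sum(2w(\eta_j)+\eta_jw'(\eta_j))}{k^2+\frac12\e^2\sum\eta_j\chi'(\eta_j)},\qquad\lambda=k^4\mu.
\]

\begin{lemma}
We have $F=\sum_j(\D U_0/\D s_j)n_j+\lambda x$. If $s_i\ge-3\delta$, then
\begin{equation}\label{eq:Fi}
F_i=\D U_0/\D s_i+\lambda s_i=\e k^3\big(f(\eta_i)+(\mu-1)a(\eta_i)\big).
\end{equation}
In particular, $F_i=-k^5s_i^2/\e$ for $s_i\ge-\e/8$, and so $U_0$ is admissible.
\end{lemma}

\begin{proof}
Differentiating \eqref{eq:U0}, we obtain
\begin{equation}\label{eq:dk}
\frac{\D k}{\D s_j}=\frac{-\e k^2\chi'(\eta_j)}{2k^2+\e^2\sum\eta_l\chi'(\eta_l)},\qquad
\frac{\D U_0}{\D s_j}=-\e k^3\Big(\frac\mu2\chi'(\eta_j)+w'(\eta_j)\Big).
\end{equation}
Hence $2U_0+\sum s_j\,\D U_0/\D s_j=k^4\mu$. Since $n_i$ is orthogonal to every other active normal, $F_i=\e k^3(\mu a(\eta_i)-w'(\eta_i))$. This is \eqref{eq:Fi}.
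\end{proof}

\begin{definition}
A \emph{polyhedral well} is a function $U=U_0+\Psi$ on $B_\delta$, where $\Psi$ is admissible and $\|\Psi\|_{C^4(B_\delta)}\le\e$. Its \emph{Hill region} is $D=\{x\in\Hy\cap B_\delta:U(x)\ge0\}$.
\end{definition}

\begin{lemma}\label{le:hill}
We have $U_0\le-1$ on $\Hy\cap(B_{3\delta}\setminus B_{\delta/2})$. The Hill region is a smooth ball on which $s_i\le C\e^{1/3}$ for all $i$, and $0$ is a regular value of $U|_{\Hy}$.
\end{lemma}

\begin{proof}
Since $U_0=k^2(\frac12-k^3\sum(s_i^+)^3/3\e)+O(\e^2)$, we have $U_0\le-1$ unless $\max s_i\le C\e^{1/3}$. Along a unit speed geodesic issuing from $o$,
\[
ds_i/dt=(s_i\cosh t-s_i(o))/\sinh t,
\]
which is at least $c$ when $i$ is active. So the set $\{\max s_i\le C\e^{1/3}\}\subset\Hy$ is star-shaped about $o$ and lies in $B_{\delta/2}$. On this set $\lambda$ is bounded, and \eqref{eq:Fi} gives $\D U_0/\D s_j=-k^5(s_j^+)^2/\e+O(\e^{1/3})$. At a zero of $U$, some $s_j$ exceeds $c\e^{1/3}$, and therefore $dU/dt\le-c\e^{-1/3}+C<0$. As $U(o)>0$, every such geodesic crosses $\{U=0\}$ exactly once, transversally.
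\end{proof}

\subsection{Invariant sets}

Let $M=\{(x,\dot x):x\in D,\ \ip{\dot x}{\dot x}=2U\}$ be the energy surface. By Lemma \ref{le:hill}, it is diffeomorphic to $S^{2d-1}$. Admissibility gives $\ddot s_i=O(s_i^2)$ for fixed $\e$, so that
\[
\Gamma_i=\{(x,\dot x)\in M:s_i=\dot s_i=0\}
\]
is invariant. It is a submanifold of codimension two, because $dU(n_i)=0$ on $\{s_i=0\}$, and hence $0$ is also a regular value of $U$ on $\Hy\cap\{s_i=0\}$. It follows that
\[
\Omega=M\setminus\textstyle\bigcup_i\Gamma_i
\]
is open, connected, invariant and of full measure.

We now return to Euclidean space. In the Poincar\'e ball $|q|<1$, put
\begin{equation}\label{eq:V}
x(q)=\frac{(1+|q|^2,2q)}{1-|q|^2},\qquad V(q)=-\frac{4U(x(q))}{(1-|q|^2)^2}.
\end{equation}
In the canonical coordinates $(q,p)$, the Hamiltonian of \eqref{eq:motion} equals $\frac14(1-|q|^2)^2H$, with $H$ as in \eqref{eq:H}. Thus $M$ is identified with the part of $\{H=0\}$ lying over $D$, and the flow of $H$ on $M$ is a smooth time change of \eqref{eq:motion}. We call it the \emph{Newtonian flow} of the well.

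\subsection{Main result}

A flow is \emph{hyperbolic} if, almost everywhere, all its Lyapunov exponents other than the one in the flow direction are non-zero. The invariant measure is always the Liouville measure.

\begin{theorem}\label{th:main}
Let $d=3$ or $4$. There is a polynomial $V$ on $\R^d$, whose part of highest degree is a positive multiple of an even power of $|q|$, with the following properties. The number $0$ is a regular value of $H=\frac12|p|^2+V(q)$, the surface $\{H=0\}$ is diffeomorphic to $S^{2d-1}$, and the Hamiltonian flow on it is hyperbolic and Bernoulli. In particular, this flow is ergodic and mixing, and has positive entropy.
\end{theorem}

\begin{remark}
The bound $d\le4$ is needed only for the existence of $P$. There are no compact right-angled hyperbolic polytopes in higher dimensions (see \cite{pv}).
\end{remark}

\subsection{Dynamics inside a wall}

Consider an orbit of \eqref{eq:motion} in $\Omega$, and a solution $\xi=(J,\dot J)$ of the linearized equation tangent to $M$. Thus $\ip Jx=0$ and $\ip{\dot J}{\dot x}=dU(J)$. Let $I$ be an orthogonal set containing all active indices, and let $E_I$ be the orthogonal complement of the $n_i$, $i\in I$. We decompose
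\[
x=z+\sum_{i\in I}s_in_i,\qquad J=A+\sum_{i\in I}J_in_i,\qquad B=\dot A,\qquad z,A,B\in E_I.
\]
For $i\in I$ we introduce the following variables, often omitting the index:
\[
y=s_i/\e,\qquad v=\dot y,\qquad\rho=\big(v^2+\tfrac23|y|^3\big)^{1/6}>0,\qquad m=\min(1,2\rho^2).
\]
Note that $m=1$ for $y\le-1$. The remainders $R$ and $r$ are defined by
\[
\ddot y=f(y)+R,\qquad\ddot J_i=f'(y)J_i+r.
\]

Without the remainders, the motion in the wall $y>0$ has the first integral $u=\rho^3$. The variation of this integral and a conjugate variable are
\[
K=\frac{y^2J_i+v\dot J_i}{u},\qquad Y=\frac{vJ_i-\frac23y\dot J_i}{u}\qquad(y>0).
\]
Conversely, $uJ_i=vY+\frac23yK$ and $u\dot J_i=vK-y^2Y$. For $y\le0$, we set $(Y,K)=(J_i,\dot J_i)$. Crossings of $y=0$ are transversal, and at a crossing the pair $(Y,K)$ is either continuous or changes sign. For $y>0$, direct differentiation gives
\[
\dot u=vR/u,\qquad(uK)^{\textstyle\cdot}=R\dot J_i+vr,\qquad(uY)^{\textstyle\cdot}=\tfrac13uK+RJ_i-\tfrac23yr,
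\]
and therefore
\begin{equation}\label{eq:YK}
\dot Y=\frac K3+\frac23\Big(\frac{yRK}{u^2}-\frac{yr}{u}\Big),\qquad\dot K=-\frac{y^2RY}{u^2}+\frac{vr}{u}.
\end{equation}
So in these variables the wall acts, to leading order, as a shear with the same sign as free flight.

\subsection{Preliminary lemmas}

We measure $\xi$ with the weighted norm
\[
\nx^2=|A|^2+|B|^2+\sum_{i\in I}(m_iY_i^2+K_i^2).
\]
Adding inactive indices to $I$ changes it by a bounded factor. The errors will be controlled by
\[
\Lambda=1+\sum_i\frac{(s_i^+)^2}{\e},\qquad\omega=\e^{1/6}\Lambda+\sum_{i\text{ active}}|\dot s_i|.
\]
Velocities are bounded, so $\omega\le C\Lambda\le C\e^{-1/3}$. For an active index, we have $|y|\le C\rho^2$, $|v|\le\rho^3$, and
\begin{equation}\label{eq:elem}
\begin{gathered}
|s_i|\le C\e^{1/3}m,\qquad\e y^2\le C\Lambda m,\qquad\e^{2/3}|y|\le C\omega m,\\
\e\rho^3\le C\min(1,\omega)\sqrt m,\qquad\sqrt m\,|J_i|\le C\nx.
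\end{gathered}
\end{equation}
The last inequality follows from $|J_i|\le|Y|+C|K|/\rho$. The others are immediate when $m<1$. When $m=1$, they follow from Lemma \ref{le:hill}, from $\e^{2/3}|y|=\e^{1/6}(\e y^2)^{1/2}$, and from $\e\rho^3\le|\dot s_i|+\e^{1/4}(\e y^2)^{3/4}$.

Set $(\alpha,\beta)=(1,f'(y))$ for $y\le0$, and $(\alpha,\beta)=(\frac13,0)$ for $y>0$.

\begin{lemma}\label{le:lin}
We have $\lambda=1+O(\omega)$, $d\lambda(J)=O(\Lambda\nx)$, $d\Psi(J)=O(\e\nx)$, and
\[
\dot B=\lambda A+d\lambda(J)z+O(\e\nx).
\]
For every active index,
\begin{gather}
|R|\le C\min(y^2,\omega m|y|),\qquad|r|\le C\omega\sqrt m\,\nx,\label{eq:Rr}\\
\dot Y=\alpha K+O(\omega\nx),\qquad\dot K=\beta Y+O(\omega\sqrt m\,\nx).\label{eq:lin}
\end{gather}
\end{lemma}

\begin{proof}
On $D$ we have $k=1+O(\e^{2/3})$, $\mu=O(1)$ and $\mu-1=O(\e^{1/3}\Lambda)$. For active $j$, \eqref{eq:dk} and the definition of $\mu$ give $\D k/\D s_j=O(|s_j|)$ and $\D\mu/\D s_j=O(|s_j|+s_j^2/\e)$. By \eqref{eq:elem}, it follows that
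\[
dk(J)=O(\e^{1/3}\nx),\qquad d\mu(J),\ d\lambda(J)=O(\Lambda\nx).
\]

Next, let $G=F[\Psi]$ and $G_i=\ip G{n_i}$, so that $\|G\|_{C^3}\le C\e$. Denote by $\D_j$ the derivative in the direction $n_j$. By admissibility, $\D_j\Psi$ vanishes on the hyperplane $\{s_j=0\}$. For $e\perp n_j$, the vectors $e$ and $x$ are tangent to this hyperplane, and so
\[
\D_j\ip Ge=d(\D_j\Psi)(e)+\ip xe\big(3\D_j\Psi+d(\D_j\Psi)(x)\big)
\]
vanishes there too. Since $|s_j|\le Cm_j$ for $j\in I$, both $d\Psi(J)$ and the $E_I$-component of $dG(J)$ are $O(\e\nx)$. The $E_I$-component of $F$ is $\lambda z$, and the formula for $\dot B$ follows. Moreover, $G_i$ and $dG_i$ vanish on $\{s_i=0\}$, and $\D_jG_i$ vanishes also on $\{s_j=0\}$ for $j\in I$, $j\neq i$. Hence
\[
G_i=O(\e s_i^2),\qquad dG_i(J)=O(\e|s_i|)\Big(|A|+|J_i|+\sum_{j\ne i}|s_jJ_j|\Big)=O(\e\sqrt{m_i}\,\nx).
\]
The contribution of $\Psi$ to $R$ and $r$ therefore satisfies \eqref{eq:Rr}.

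For $y\ge-\frac18$, the contribution of $U_0$ is
\[
R=(1-k^5)y^2,\qquad r=2(1-k^5)yJ_i-5k^4\e y^2\,dk(J),
\]
and \eqref{eq:Rr} follows from \eqref{eq:elem}. For $-1\le y\le-\frac18$, we have $m\ge c$, and the contribution is $R=k^3(f(ky)+(\mu-1)a(ky))-f(y)$. This expression and its $y$-derivative are $O(|k-1|+|\mu-1|)=O(\min(1,\omega))$. The variations of $k$ and $\mu$ add $O(\e\Lambda\nx)$ to $r$. This proves \eqref{eq:Rr}.

For $y<0$, \eqref{eq:lin} is now immediate. For $y>0$, it follows from \eqref{eq:YK}, because $yR/u^2=O(\omega m/\rho^2)$, $y/u=O(1/\rho)$ and $y^2R/u^2=O(\omega m)$.
\end{proof}

We next show that the errors are small on average. Let $\Pi_L=\{-1\le y\le L,\ |v|\le L^2\}$, and call a time \emph{good} if $(y_i,v_i)\in\Pi_L$ for every active $i$.

\begin{lemma}\label{le:window}
There exist $t_0>0$ and $L\ge2$, independent of $\e$, such that along every orbit in $\Omega$:
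\begin{enumerate}
\item $\int_0^{t_0}\Lambda\,dt\le C$ and $\int_0^{t_0}\omega\,dt\le C\e^{1/6}$;
\item $c\|\xi(0)\|\le\|\xi(t)\|\le C\|\xi(0)\|$ for $0\le t\le t_0$;
\item the good times in $[0,t_0]$ have measure at least $t_0/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $t_0$ so small that each $s_i$ changes by at most $\delta$ during $[0,t_0]$, and let $I=\{i:s_i(x(0))\ge-2\delta\}$. This set is orthogonal and contains every index that becomes active. For $i\in I$, \eqref{eq:Fi} shows that $\ddot y=-g(t)y$, where $|g|\le C$ when $y\le0$, and $y/2\le g\le2y$ when $y\ge0$.

(1) Since $\dot s_i$ is bounded and $\ddot s_i\le C-(s_i^+)^2/2\e$, we obtain $\int\Lambda\,dt\le C$, and then $\int|\ddot s_i|\,dt\le C$. Integrating by parts,
\[
\int_{\{s_i>-\e\}}\dot s_i^2\,dt=\big[(s_i+\e)^+\dot s_i\big]_0^{t_0}-\int_0^{t_0}(s_i+\e)^+\ddot s_i\,dt=O(\e^{1/3}).
\]
The bound for $\omega$ follows from the Cauchy--Schwarz inequality.

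(2) When $m<1$, we have $\ddot y=O(y^2)$, so $(\rho^6)^{\textstyle\cdot}=O(\rho^7)$. Thus $\dot m=O(m)$. For an active index, $\beta=O(m)$. For an inactive $i\in I$, we have $\ddot J_i=\lambda J_i+s_i\,d\lambda(J)+dG_i(J)=O(\Lambda\nx)$. Together with Lemma \ref{le:lin}, this gives $|\frac d{dt}\nx^2|\le C\Lambda\nx^2$. Now apply (1).

(3) Decrease $t_0$ so that the non-zero solutions of $\ddot y=-gy$ with $|g|\le C$ have two properties on intervals of length at most $t_0$. They vanish at most once. Moreover, if $|y|\le1\le|v|$ at some time, then $v$ keeps its sign and at least half of its size.

The first property shows that $\{t:y\ge0\}$ is an interval, and $y$ is concave on it. By Sturm comparison, the time spent in $\{y\ge L\}$ is at most $\pi\sqrt{2/L}$. By concavity, the time spent in $\{0\le y\le L,\ |v|\ge L^2\}$ is at most $2/L$. The set $\{t:y<0\}$ has at most two components, so by the second property the time spent in $\{-1\le y<0,\ |v|\ge L^2\}$ is at most $4/L^2$. As $|I|\le d$, it suffices to take $L$ large.
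\end{proof}

\section{Hyperbolicity}\label{se:hyp}

In this section, we construct a quadratic form that increases along the linearized flow on $\Omega$. The vectors on which it is non-negative form a strictly invariant cone field.

\subsection{A cone field for one wall}

By \eqref{eq:lin}, the derivative of $YK$ is $\alpha K^2+\beta Y^2$ to leading order. This is degenerate inside the wall, so we add a correction. Let $\cX=v\D_y+f(y)\D_v$.

\begin{lemma}\label{le:b}
There is a $C^1$ function $b$ on $\R^2\setminus\{0\}$, independent of $\e$ and vanishing for $y\le-\frac18$, such that $|b|\le C\sqrt m$, $|\D_vb|\le C/\rho^2$, and the form
\[
\mathcal D=\alpha K^2+2\alpha bYK+(\beta+\cX b)Y^2
\]
is non-negative for $y\ge-1$ and at least $c(K^2+mY^2)$ on $\Pi_L$.
\end{lemma}

\begin{proof}
Let $b_0=-v/\rho^2+yv/2\rho^4$. This function is homogeneous of degree one under $(y,v)\mapsto(t^2y,t^3v)$. For $y\ge0$, we have $\cX\rho=0$ and $y\le(3/2)^{1/3}\rho^2$, so
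\[
\cX b_0=\frac{y^2}{\rho^2}\Big(1-\frac y{2\rho^2}\Big)+\frac{v^2}{2\rho^4}\ge c\rho^2.
\]
By continuity and homogeneity, $\cX b_0\ge c\rho^2-Cy^-$ for $y\ge-\frac14$.

Let $\psi=\psi_1(y)\psi_2(\rho)$, where $\psi_1,\psi_2$ are smooth and take values in $[0,1]$. We require $\psi_1=0$ for $y\le-\frac18$, $\psi_1=1$ for $y\ge-\frac1{16}$, $\psi_2=1$ for $\rho\le L$, and $\psi_2=0$ for $\rho\ge2L$. Then $b_0\cX\psi=O(y^-)$. Set $b=\kappa\psi b_0$. Since $\beta\ge cy^-$ for $y\ge-1$, and $b^2\le C\kappa^2\psi\rho^2$, a small $\kappa>0$ gives
\[
\mathcal D\ge\tfrac12\alpha K^2+(\beta+\cX b-2\alpha b^2)Y^2\ge\tfrac16K^2+c(\psi\rho^2+y^-)Y^2.
\]
On $\Pi_L$ we have $\rho\le L$, so either $\psi=1$ or $y^-\ge\frac1{16}$.
\end{proof}

\subsection{The cone field of a well}

For tangent vectors based in $\Omega$, define
\[
Q(\xi)=\ip AB+\sum_{i\in I}\big(Y_iK_i+b(y_i,v_i)Y_i^2\big),\qquad
\theta(\xi)=\ip J{\dot x}-\frac23\sum_is_i^+\dot J_i.
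\]
An inactive index contributes $J_i\dot J_i$ to the first sum. Hence $Q$ does not depend on $I$, and it is continuous over $\Omega$. In the next two proofs, $I$ is the set of indices active at the time considered.

The linear form $\theta$ measures the component along the vector field $Z=(\dot x,\ddot x)$ of the flow. We denote by $Q(\cdot,\cdot)$ the bilinear form of $Q$.

\begin{lemma}\label{le:theta}
We have $\dot\theta=O(\omega\nx)$, $\theta(Z)=1+O(\e^{2/3})$, $Q(\xi,Z)=O(\nx)$ and $Q(Z)=O(1)$.
\end{lemma}

\begin{proof}
Since $\ip{\dot J}{\dot x}=\ip J{\ddot x}=dU(J)$,
\[
\dot\theta=2\,dU(J)-\frac23\sum_{y_i>0}(\dot s_i\dot J_i+s_i\ddot J_i).
\]
By \eqref{eq:Fi} and \eqref{eq:elem}, $\D U_0/\D s_i=-\e(y_i^+)^2+O(\omega m_i)$ for active $i$. For $y_i>0$, we also have $s_i\ddot J_i=-2\e y_i^2J_i+O(\omega\nx)$. Therefore
\[
\dot\theta=-\frac23\sum_{y_i>0}\e u_iK_i+O(\omega\nx)=O(\omega\nx).
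\]
Next, $\theta(Z)=2U-\frac23\sum s_i^+\ddot s_i=k^2+O(\e)$, because the cubic terms cancel.

For the vector $Z$, the components $A$ and $B$ are bounded, and $(J_i,\dot J_i)=\e(v,f(y)+R)$. If $y>0$, then $Y=\e(u-\frac23yR/u)$ and $K=\e vR/u$. In both cases $y>0$ and $-1\le y\le0$, \eqref{eq:elem} and \eqref{eq:Rr} give $Y=O(1)$ and $K=O(m)$. The last two estimates follow.
\end{proof}

\begin{lemma}\label{le:Q}
Let $\mathbf 1$ be the indicator function of the good times. Then
\[
\dot Q\ge c\,\mathbf 1\nx^2-C\theta^2-C\omega\nx^2.
\]
\end{lemma}

\begin{proof}
We have $\dot b=\cX b+R\,\D_vb$, and $R\,\D_vb=O(\omega m)$. So \eqref{eq:lin} implies
\[
\tfrac d{dt}(YK+bY^2)=\mathcal D+O(\omega\nx^2).
\]
The relation $\ip Jx=0$ gives $\ip Az=-\sum_Is_iJ_i=O(\e^{1/3}\nx)$. Hence, by Lemma \ref{le:lin},
\[
\tfrac d{dt}\ip AB=\ip BB+\ip AA+O(\omega\nx^2).
\]
Differentiating $\ip Jx=0$, we find
\[
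\ip Bz=-\theta-\sum_{i\in I}\big(s_i+\tfrac23s_i^+\big)\dot J_i.
\]
For $y>0$ we have $|s_i\dot J_i|\le C\e u|Y|+s_i|K|$, and for $y\le0$ we have $|s_i\dot J_i|\le\e|K|$. By \eqref{eq:elem}, the sum is $O(\min(1,\omega)\nx)$. Thus $\ip Az^2+\ip Bz^2\le2\theta^2+C\omega\nx^2$.

Finally, $z$ is bounded and $\ip zz\le-1$. It follows that $\ip ee\ge c|e|^2-C\ip ez^2$ for every vector $e$. Apply this to $e=A$ and $e=B$, and use Lemma \ref{le:b}.
\end{proof}

\subsection{Hyperbolicity}

The linearized flow acts on the quotient bundle $TM/\R Z$. Its action along an orbit does not depend on the time parametrization.

\begin{theorem}\label{th:cone}
If $\e$ is sufficiently small, then every polyhedral well admits a continuous quadratic form $\cQ$ on $(TM/\R Z)|_\Omega$ that is strictly increasing along the orbit of every non-zero vector.
\end{theorem}

\begin{proof}
By Lemma \ref{le:theta}, we may identify the quotient bundle with $\ker\theta$. Let $\bar Q$ be the form induced by $Q$. Take $\xi(0)\in\ker\theta$ with $\|\xi(0)\|=1$. Lemmas \ref{le:window} and \ref{le:theta} give $\theta(\xi(t))=O(\e^{1/6})$ on $[0,t_0]$. Integrating the inequality of Lemma \ref{le:Q}, we obtain
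\[
Q(\xi(t_0))-Q(\xi(0))\ge c-C\e^{1/6}.
\]
To bring $\xi(t_0)$ into $\ker\theta$, we subtract a multiple $O(\e^{1/6})$ of $Z$. By Lemma \ref{le:theta}, this changes $Q$ by $O(\e^{1/6})$. Hence $\bar Q(\xi(t_0))>\bar Q(\xi(0))$ for small $\e$. The form $\cQ(\xi(0))=\int_0^{t_0}\bar Q(\xi(t))\,dt$ is continuous, and its derivative along the flow is $\bar Q(\xi(t+t_0))-\bar Q(\xi(t))>0$.
\end{proof}

We fix such an $\e$ for the rest of the paper. From now on, constants may depend on it.

\begin{theorem}\label{th:hyp}
Every smooth time change $\phi_t$ of \eqref{eq:motion} is hyperbolic, and all its periodic orbits in $\Omega$ are hyperbolic. The form $\cQ$ has signature $(d-1,d-1)$ at every point of $\Omega$.
\end{theorem}

\begin{proof}
Over a compact subset of $\Omega$, continuity gives constants such that $|\cQ(\xi)|\le C|\xi|^2$ and
\begin{equation}\label{eq:gain}
\cQ(D\phi_1\xi)-\cQ(\xi)\ge c|\xi|^2,\qquad\cQ(\xi)-\cQ(D\phi_{-1}\xi)\ge c|\xi|^2.
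\end{equation}
Almost every $\phi_1$-orbit visits some such set with positive frequency in both time directions, and so does every periodic orbit in $\Omega$. Let $\xi\ne0$ be based on such an orbit. If $\cQ(\xi)\ge0$, then $\cQ$ becomes positive, and by \eqref{eq:gain} it is multiplied by a definite factor greater than one at each visit. So $\xi$ grows exponentially in the future. Likewise, if $\cQ(\xi)\le0$, then $\xi$ grows exponentially in the past. Thus there is no zero exponent, and $\cQ$ is negative on the stable space and positive on the unstable space. Both spaces have dimension $d-1$, since the flow on the quotient is symplectic.

Passing to limits, we find at every point of $\Omega$ a subspace of dimension $d-1$ on which $\cQ\ge0$, and one on which $\cQ\le0$. Their images under $D\phi_1$ and $D\phi_{-1}$, respectively, are definite. This determines the signature.
\end{proof}

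\section{Ergodicity}\label{se:erg}

In this section, $\phi_t$ is the Newtonian flow of a polyhedral well, and $x$ denotes a point of $M$. We adapt the argument of \cite{k2} so as to control also the eigenfunctions of $\phi_t$.

\subsection{Invariant manifolds}

For small $\kappa>0$, the form $p\cdot dq-\kappa\,d(p\cdot\nabla V)$ takes the value $|p|^2+\kappa|\nabla V|^2-\kappa V''(p,p)>0$ on the Hamiltonian vector field. Hence it is a contact form on $M$, and its Reeb flow $\psi_t$ is a smooth time change of $\phi_t$. We use the following results of Pesin theory \cite{p,bp}. They hold for smooth hyperbolic flows preserving a smooth measure on a closed manifold, together with their time-reversed versions.

\begin{enumerate}
\item[(P1)] Almost every $x$ has an injectively immersed stable manifold $W^s(x)$, tangent to the stable space at $x$. Its points approach the orbit of $x$ exponentially, and its tangent vectors contract exponentially. There is $r>0$ such that, for a set of integer times of positive frequency, the stable manifold of the iterate of $x$ contains a compact disc of intrinsic radius $r$ around that iterate. The frequency tends to one as $r\to0$.
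\item[(P2)] An invariant set of full measure has full measure in the weak unstable manifold of almost every point. If $E$ is a null subset of a smooth disc of complementary dimension, then the points whose weak stable manifolds cross this disc transversally at a point of $E$ form a null set.
\item[(P3)] A weakly mixing flow in this class is Bernoulli (see also \cite{ow}).
\end{enumerate}

We apply (P1) and (P2) to $\psi_t$. Its stable and unstable manifolds are tangent to the contact distribution, and so they are uniformly transverse to the flow. Fix $x_0\in\Omega$ and a small transversal $\Sigma$ through $x_0$. Choose coordinates $(\zeta_+,\zeta_-)\in\R^{d-1}\times\R^{d-1}$ on $\Sigma$, centered at $x_0$, in which $\cQ_{x_0}=|d\zeta_+|^2-|d\zeta_-|^2$.

\begin{lemma}\label{le:size}
There are $r_0>0$ and $\gamma<1$ with the following property. For almost every $x\in\Sigma$ near $x_0$, the weak stable manifold of $x$ contains a smooth $\gamma$-Lipschitz graph $G^s(x)\subset\Sigma$ through $x$ over the ball $|\zeta_-|\le r_0$. Likewise, the weak unstable manifold contains such a graph $G^u(x)$ over $|\zeta_+|\le r_0$. The same holds for $x=x_0$ if $x_0$ is periodic.
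\end{lemma}

\begin{proof}
By (P1), there is a compact set $\mathcal L\subset\Omega$ such that, for infinitely many integers $j>0$, the point $\psi_jx$ lies in $\mathcal L$ and has a stable disc of radius $r$. Hence $W^s(x)\subset\Omega$, and along the orbit of a tangent vector of $W^s(x)$ the increasing function $\cQ$ tends to zero. So $-\cQ$ is a continuous Riemannian metric on $W^s(x)$, which the flow contracts. By \eqref{eq:gain}, over any compact subset of $\Omega$ this metric is comparable to the ambient one, and $\psi_1$ contracts it by a definite factor. The constants involved depend only on that compact set.

We claim that the metric is complete. Consider a curve of finite length in $W^s(x)$ starting at $x$, and let $l_j$ be the length of its image under $\psi_j$. At the times $j$ above, an initial piece of length $\min(l_j,c)$ lies in a fixed compact neighborhood of $\mathcal L$ in $\Omega$. Thus $l_{j+1}\le l_j-c'\min(l_j,c)$ at these times, and $l_{j+1}\le l_j$ always. Hence $l_j\to0$. Some image of the curve then lies in a stable disc, and so the curve has an endpoint in $W^s(x)$. This proves the claim.

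In a small flow box around $\Sigma$, \eqref{eq:gain} shows that the tangent vectors of $W^s(x)$ satisfy $|d\zeta_+|\le\gamma|d\zeta_-|$ and have length at most $C|d\zeta_-|$. Here $\gamma<1$ and $C$ are independent of $x$. The projection of $W^s(x)$ to $\zeta_-$ is therefore a local diffeomorphism in the box, and by completeness the segments in a ball of fixed radius can be lifted. Projecting the resulting disc to $\Sigma$ along the flow, we obtain $G^s(x)$. The unstable case is symmetric, and the argument applies also to a hyperbolic periodic point.
\end{proof}

In particular, for $x,x'$ near $x_0$, the graphs $G^u(x)$ and $G^s(x')$ meet at exactly one point, transversally.

\subsection{Ergodicity and the Bernoulli property}

\begin{theorem}\label{th:erg}
The Newtonian flow of a polyhedral well is ergodic. It is Bernoulli if it has two periodic orbits in $\Omega$ whose periods have an irrational ratio.
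\end{theorem}

\begin{proof}
For a continuous function $g$ and $a\in\R$, let
\[
g^\pm(x)=\lim_{t\to\pm\infty}\frac1t\int_0^te^{-ias}g(\phi_sx)\,ds.
\]
The set $\Xi$ where both limits exist and agree is invariant and has full measure. Also, $g^\pm\circ\phi_t=e^{iat}g^\pm$. The time change is smooth and the convergence in (P1) is exponential. So every point of $G^s(x)$ is asymptotic to $x$ under $\phi_t$ after a time shift depending continuously on the point. Therefore, for almost every $x$, the restriction of $g^+$ to $G^s(x)$ is $g^+(x)$ times a continuous function of modulus one. This function equals $1$ if $a=0$. The same holds for $g^-$ on $G^u(x)$.

Let $a=0$. By (P2), we can choose $x$ near $x_0$ such that $\Xi$ has full measure in $G^u(x)$. Again by (P2), for almost every $x'$ near $x_0$, the point $G^u(x)\cap G^s(x')$ belongs to $\Xi$. Hence $g^+(x')=g^-(x)$. So $g^+$ is almost everywhere constant near each point of $\Omega$. As $\Omega$ is connected and has full measure, the flow is ergodic.

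Now suppose that $\phi_t$ has an eigenfunction with eigenvalue $e^{iat}$. Choose $g$ not orthogonal to it. By ergodicity, $|g^\pm|$ is almost everywhere a positive constant. Let $x_0\in\Omega$ be periodic with period $T_0$. Let $\Phi$ be the Poincar\'e map of $\Sigma$ near $x_0$, and $T$ its return time.

Choose $x$ as above, and let $x_1=G^u(x)\cap G^s(x_0)$. By the inclination lemma, $\Phi^nG^u(x)$ contains discs $G_n$ converging in $C^1$ to a local unstable manifold of $x_0$. The set $\Xi$ has full measure in each of them. By (P2), for almost every $x'$ near $x_0$, the points $x_n'=G_n\cap G^s(x')$ belong to $\Xi$ for all large $n$. Then
\begin{equation}\label{eq:eig}
g^+(x'_n)=\exp\Big(ia\sum_{j=1}^nT(\Phi^{-j}x'_n)\Big)\,g^-(\Phi^{-n}x'_n).
\end{equation}
The points $x_n'$ converge in $G^s(x')$, and $\Phi^{-n}x_n'$ converges to $x_1$ in $G^u(x)$. So the values of $g^\pm$ in \eqref{eq:eig} have non-zero limits. The distance from $\Phi^{-j}x_n'$ to $x_0$ is $O(\nu^j+\nu^{n-j})$ for some $\nu<1$. By dominated convergence, applied to the two halves of the sum, $\sum_{j=1}^n(T(\Phi^{-j}x_n')-T_0)$ converges. It follows that $e^{ianT_0}$ converges, that is, $aT_0\in2\pi\Z$.

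If two periods have an irrational ratio, this forces $a=0$. The flow is then weakly mixing, and (P3) applies.
\end{proof}

\section{Polynomial wells}\label{se:poly}

In this section, we approximate polyhedral wells by wells whose Euclidean potentials are polynomials, and prove Theorem \ref{th:main}.

\subsection{Homogeneous coordinates}

We use coordinates $(X,\tau)\in\R^{d,1}\times\R$, and write $X_i=\ip X{n_i}$. A function $U$ on $B_r$ is identified with the function $\tau^{-2}U(X/\tau)$ on the cone $\cC_r=\{\tau>0,\ X/\tau\in B_r\}$. Let
\[
L_i=\tau\D_i-X_i\D_\tau.
\]
At $\tau=1$, we have $L_iU=\ip{F[U]}{n_i}$. Accordingly, we say that a homogeneous function $W$ of any degree is \emph{admissible at $i$} if $L_iW$ is divisible by $X_i^2$. This property is preserved by products and by quotients with non-vanishing denominator. It holds whenever $W$ is divisible by $X_i^3$.

Put $\ell=(X^0+\tau)/2$ and $\iota(q)=((1+|q|^2,2q),1-|q|^2)$, so that $\ell\circ\iota=1$. Let $\cP_j$ be the space of the functions of degree $j$ that are homogeneous polynomials divided by powers of $\ell$. For $W\in\cP_{-2}$, the potential \eqref{eq:V} is the polynomial $-4W\circ\iota$. By the Weierstrass theorem on the hyperplane $\ell=1$, smooth homogeneous functions of degree $j$ can be approximated by elements of $\cP_j$, with all derivatives, on compact subsets of $\{\ell>0\}$.

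With $\Delta=\tau^{-1}\D_\tau$, define the operators
\[
S_i=1-X_i\D_i+\tfrac12X_i^2\D_i^2,\qquad T_i=\big(1+\tfrac12X_i^2\Delta\big)S_i.
\]
They preserve the degree and fix the constants. We have $\D_iS_i=\frac12X_i^2\D_i^3$ and $L_i=\tau(\D_i-X_i\Delta)$. Hence, on $\tau\ne0$, the following hold.
\begin{enumerate}
\item[(a)] $T_iW$ is admissible at $i$ for every $W$.
\item[(b)] If $W$ is admissible at $i$, then $W-T_iW$ is divisible by $X_i^3$. Indeed, it is admissible at $i$ and vanishes on $\{X_i=0\}$.
\item[(c)] If $n_i\perp n_j$, then $T_i$ commutes with $T_j$ and with multiplication by $X_j$.
\end{enumerate}
For an orthogonal set $I$, let $T_I=\prod_{i\in I}T_i$. This operator has order at most $3d$. We set $\nu=5d+3$.

\subsection{Approximation}

\begin{lemma}\label{le:approx}
Every admissible function $U$ on a neighborhood of $B_{2\delta}$ is a limit in $C^4(B_{2\delta})$ of admissible elements of $\cP_{-2}$.
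\end{lemma}

\begin{proof}
Let $x_0\in B_{2\delta}$ and $I=\{i:s_i(x_0)=0\}$. The components of $X/(\tau^2+\sum_IX_i^2)^{1/2}$ along $E_I$ and along the $n_i$, $i\in I$, form a system of projective coordinates near $x_0$. For $i\in I$, the field $L_i$ annihilates all of them except the one along $n_i$. So a product of bump functions of these coordinates, each constant near its center, is admissible if its support is small. Dividing by a finite sum of such functions, we obtain an admissible partition of unity. We may thus assume that $U$ vanishes near $\{X_j=0\}$ for all $j\notin I$.

Write
\[
U=\sum_{I'\subset I}T_{I'}g_{I'},\qquad g_{I'}=\prod_{i\in I\setminus I'}(1-T_i)\,U.
\]
By (b) and (c), and since $g_{I'}$ vanishes near the other hyperplanes,
\[
g_{I'}=h\,\tau^\nu\prod_{j\notin I}X_j^\nu\prod_{i\in I\setminus I'}X_i^3
\]
with $h$ smooth and homogeneous. Replace $h$ by a $C^{4+3d}$-close element of the appropriate $\cP_j$, and apply $T_{I'}$. The factor $\tau^\nu$ cancels the poles of $\Delta$, so the result lies in $\cP_{-2}$. It is admissible at $i\in I'$ by (a) and (c), and it is divisible by $X_j^3$ for all $j\notin I'$.
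\end{proof}

It remains to ensure that the energy surface has no other components.

\begin{lemma}\label{le:outside}
Suppose that $\iota(q_0)\notin\cC_\delta$. There exist $\Theta\in\cP_0$ and a linear form $\ell'$, not vanishing on $\iota(\R^d)$, such that $|\Theta(\iota(q_0))|>1$, $|\Theta|<1$ on $B_\delta$, $\Theta/\ell'\in\cP_{-1}$, and $\Theta^{2n}/\ell'^2$ is admissible for all $n\ge2$.
\end{lemma}

\begin{proof}
The $X$-component of $\iota(q)$ is non-zero and satisfies $\ip XX\le0$. So $I=\{i:X_i(\iota(q_0))=0\}$ is orthogonal. Choose a timelike $e\in E_I$ and let $\ell'=\ip Xe$. This form does not vanish on $\iota(\R^d)$, and $L_i\ell'=0$ for $i\in I$.

Let $S=\sum_{l=0}^{2d}(-\tau)^l\D_\tau^l/l!$. Since $\D_\tau S=\tau^{2d}\D_\tau^{2d+1}/(2d)!$, the operator $T_IS$ has polynomial coefficients. It has order at most $5d$ and fixes the constants. Put
\[
g=\Big(\ell'\prod_{j\notin I}X_j\Big)^\nu,\qquad\Theta=T_IS(gh),\qquad h\in\cP_{-\deg g}.
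\]
Choose $h$ close in $C^{5d}$ to $2/g$ near $\iota(q_0)$, and to $0$ near $B_\delta$. Then $\Theta$ satisfies the two inequalities. It is admissible at every $i\in I$, and it is divisible by $\ell'$ and by $X_j$ for $j\notin I$. The remaining claims follow.
\end{proof}

\begin{lemma}\label{le:poly}
Let $\Psi$ be admissible near $B_{2\delta}$, with $\|\Psi\|_{C^4(B_{2\delta})}\le\e/2$. There are admissible $W\in\cP_{-2}$, arbitrarily close to $U_0+\Psi$ in $C^4(B_\delta)$, such that the polynomial $V=-4W\circ\iota$ is positive outside $\iota^{-1}(\cC_\delta)$ and has a positive multiple of an even power of $|q|$ as its part of highest degree.
\end{lemma}

\begin{proof}
Let $W_1$ be an approximation of $U_0+\Psi$ given by Lemma \ref{le:approx}. By Lemma \ref{le:hill}, $W_1<0$ on $\Hy\cap(B_{2\delta}\setminus B_\delta)$. Let $\mathcal E$ be the closed set of points $q$ such that $\iota(q)$ is not interior to $\cC_{2\delta}$.

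Each $X_j\circ\iota$ is a quadratic polynomial whose leading part is a non-zero multiple of $|q|^2$. Choose $r_1\ge2$ such that $|\prod_jX_j(\iota(q))|\ge1$ for $|q|\ge r_1$. By Lemma \ref{le:outside}, finitely many sets $\{|\Theta_l\circ\iota|>1\}$ cover $\mathcal E\cap\{|q|\le r_1\}$. Let $\ell_l'$ be the corresponding linear forms, and put
\[
\Theta_\infty=\Big(\frac{X^0-\tau}{2\ell}\Big)^{\nu_1}\prod_j\frac{X_j}{\ell}.
\]
The fraction in parentheses equals $|q|^2$ at $\iota(q)$, and has modulus less than one on $B_\delta$. For large $\nu_1$, we therefore have $|\Theta_\infty|<1$ on $B_\delta$, and $\Theta_\infty\circ\iota$ has larger degree than every $\Theta_l\circ\iota$. Moreover, $|\Theta_\infty\circ\iota|\ge|q|^2$ for $|q|\ge r_1$. For $n\ge2$, the function
\[
W_2=\frac{\Theta_\infty^{2n}}{\ell^2}+\sum_l\frac{\Theta_l^{2n}}{(\ell_l')^2}
\]
is a non-negative admissible element of $\cP_{-2}$. It tends to zero in $C^4(B_\delta)$ as $n\to\infty$, and $W_2\circ\iota>|W_1\circ\iota|$ on $\mathcal E$ for large $n$. Take $W=W_1-W_2$.
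\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{th:main}]
The function $U_0$ is invariant under the symmetry group of $P$. The fixed set of the stabilizer of $u_i$ in $\R^d$ is the line $\R u_i$. So the segment of this line inside the Hill region carries a periodic orbit of the Newtonian flow. The orbit passes through $o$, hence it lies in $\Omega$, and it is hyperbolic by Theorem \ref{th:hyp}. Choose two such orbits on different lines. By symmetry, they have the same period. They persist for all wells in a small $C^4$-ball $\mathcal U$ around $U_0$, where they remain in $\Omega$ and the ratio of their periods varies continuously.

Take a point of the first segment, different from $o$ and interior to $P$. Let $\Psi\ge0$ be a non-zero bump function of the Euclidean distance in $\R^{d,1}$ from this point, supported away from the second segment and from the hyperplanes $\{s_i=0\}$. It is admissible, and we take it so small that $U_0+\Psi\in\mathcal U$ and Lemma \ref{le:poly} applies. By symmetry, both segments still carry periodic orbits. The period $2\int|dq|/\sqrt{-2V}$ decreases for the first and is unchanged for the second. So the ratio of the periods takes different values at $U_0$ and $U_0+\Psi$.

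By Lemma \ref{le:poly}, it also takes different values at two wells $W,W'\in\mathcal U\cap\cP_{-2}$ having the properties listed there. Their convex combinations belong to $\mathcal U$ and have the same properties. For one of them, the ratio is irrational. Let $V$ be its polynomial potential. Since $V>0$ outside $\iota^{-1}(\cC_\delta)$, the whole surface $\{H=0\}$ coincides with $M$. It is a regular level diffeomorphic to $S^{2d-1}$ by Lemma \ref{le:hill}, and the flow on it is hyperbolic and Bernoulli by Theorems \ref{th:hyp} and \ref{th:erg}.
\end{proof}

\end{document}
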